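\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{untheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\B}{\mathscr B}
\newcommand{\LL}{\mathbb L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\KK}{\mathsf K}
\newcommand{\cP}{\mathcal P}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Motivic class of $\B E_7$ and quasi-split groups]{On the motivic class of the classifying stack of $E_7$ and the quasi-split simply connected groups}
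\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic $0$ containing $\sqrt{-1}$, we compute the class of $\B G$ in the Grothendieck ring of stacks for every quasi-split, simply connected, absolutely almost simple group $G$ not of type $E_8$. It equals $\{G\}^{-1}$, in particular for $E_7$, ${}^2E_6$ and ${}^3D_4$, with exactly one exception: in type ${}^6D_4$ there is an explicit non-zero correction term. The equality also fails for all the other forms of these groups that have trivial Tits algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An affine algebraic group $G$ over a field $k$ gives two elements $\{G\}$ and $\{\B G\}$ of Ekedahl's Grothendieck ring of stacks \cite{E1}. If $G$ is special, they are inverse to each other. For other connected groups, it is a delicate problem to decide whether the \emph{expected class formula} $\{\B G\}=\{G\}^{-1}$ holds.

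The formula was proved for $\mathrm{PGL}_2$ and $\mathrm{PGL}_3$ by Bergh \cite{Be}, and for $\mathrm{SO}_n$ by Dhillon and Young \cite{DY} ($n$ odd) and by Talpo and Vistoli \cite{TV}. Pirisi and Talpo \cite{PT} proved it for the split groups $G_2$, $\Spin_7$ and $\Spin_8$, in characteristic not $2$ and with $\sqrt{-1}\in k$. They conjectured that it fails for $\Spin_n$ when $n\geq15$. Scavia \cite{Sc} then found a non-split torus for which it fails.

Assume that $k$ has characteristic $0$ and contains $\sqrt{-1}$. We extend the theorem of Pirisi and Talpo as follows.

\begin{untheorem}
Let $G$ be a simply connected, absolutely almost simple group over $k$, not of type $E_8$.
\begin{enumerate}[(1)]
\item If $G$ is quasi-split and not of type ${}^6D_4$, then $\{\B G\}=\{G\}^{-1}$.
\item Let $G$ be quasi-split of type ${}^6D_4$, attached to a non-Galois cubic field $E$ with Galois closure $\widetilde E$ and discriminant field $D$. Then
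$$
\{\B G\}=\{G\}^{-1}-\frac{\LL^2(\LL^2-1)(\LL^8-1)}{(\LL^{18}-1)(\LL^{24}-1)}\Big(\{\widetilde E\}-2\{E\}-\{D\}+2\Big)\neq\{G\}^{-1}.
$$
\item If $G$ has trivial Tits algebras and is not quasi-split, then $\{\B G\}\neq\{G\}^{-1}$.
\end{enumerate}
\end{untheorem}

In particular the formula holds for every split simply connected semisimple group with no factor $E_8$, while it fails for a quasi-split form of $\Spin_8$. The heart of the paper is the treatment of triality, ${}^2E_6$ and $E_7$. We need the spin groups and $F_4$ along the way, and we include full proofs for them. We make no claim about $E_8$, about groups with non-trivial Tits algebras, or about positive characteristic.

As in the papers above, we stratify representations. Here the strata carry non-neutral gerbes, and we control these with idempotents that record where a torsor is split or isotropic. The key fact is Proposition \ref{orth}: an obstruction at the prime $2$ and an obstruction at the prime $3$ give orthogonal idempotents. This cuts the computation for ${}^2E_6$ into two parts that can be done separately, and $E_7$ follows.

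Several ingredients come from elsewhere. The subgroups of $F_4$ and $E_7$ that we use are familiar in Galois cohomology \cite{Ga,LM}. The generating series of Section \ref{classical} are in the tradition of Feit and Fine \cite{FF} and of motivic Euler products \cite{Bi}. Isomorphic permutation lattices are used to produce relations between classes in \cite[Proposition 2.3]{Add}, where the result is credited to Ganz. A Brauer relation is already the error term in Scavia's example. The invariant of Section \ref{failure} is inspired by Vishik's isotropic motives \cite{Vi}.

\subsection*{Notations and conventions}
The letter $F$ denotes an extension of $k$. Stacks are of finite type, with affine stabilizers. We put $\Lambda=\ZZ[\LL^{\pm1},(\LL^n-1)^{-1}:n\geq1]$. For a finite-dimensional algebra $A$, we write $A^\times$ for its algebraic group of units over $F$.

For $a\in F^*$ let $K_a=F[x]/(x^2-a)$, with norm $N_a$ and norm one torus $U_a\cong K_a^\times/\gm$. With $\eps_a=\{K_a\}-1$, we have $\eps_a^2=1$ and $\{U_a\}=\LL-\eps_a$. We write $(a,b)$ for a quaternion algebra or its Brauer class. Note that $(a,a)=0$. For algebras with involution and Albert algebras we refer to \cite{KMRT,SV}.

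\section{Preliminaries}

\subsection{Families of classes}
For a stack $S$, let $\KK(S)$ be the Grothendieck ring of stacks over $S$, with the scissor and vector bundle relations. It is a $\Lambda$-algebra. We denote by $\int_S$ the map that forgets the morphism to $S$. An element $x\in\KK(S)$ has a \emph{value} $x(s)\in\KK(F)$ at each point $s\colon\operatorname{Spec}F\to S$, and we also write $\int_sx(s)$ for $\int_Sx$. Integration variables named $a,b,c$ range over $\gm$.

\begin{lemma}
An element of $\KK(S)$ is determined by its values.
\end{lemma}
\begin{proof}
For a scheme, spread out from the generic points and use noetherian induction. A stack is stratified by quotients $[Y/\GL_n]$. Pulling back to $Y$ and pushing forward again is multiplication by the unit $\{\GL_n\}$.
\end{proof}

We will use this lemma constantly, together with three consequences. First, $\{[X/H]\}=\{X\}/\{H\}$ if $H$ is special, for instance if $H=A^\times$. Second, dividing the stabilizers of a gerbe by a normal unipotent subgroup of dimension $d$ multiplies its class by $\LL^d$. Third, a morphism that is an equivalence on points over all fields preserves classes. Recall also that $\{\B\mu_n\}=\{\B S_n\}=1$ \cite{E2}.

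\subsection{Symmetric powers and Euler products}
The symmetric powers $[X^n/S_n]$ induce operations $\sigma^n$ on $\KK(S)$ that commute with base change. The series $\sum\sigma^n(x)t^n$ is multiplicative in $x$, and $\sigma^n(\LL x)=\LL^n\sigma^n(x)$. The proof in \cite[Section 2]{E2} works over any base. Put
$$
\Exp\Big(\sum_{n\geq1}x_nt^n\Big)=\prod_n\sum_m\sigma^m(x_n)t^{nm},
$$
and let $\Log$ be the inverse map. Both commute with $t\mapsto\LL t$ and with $t\mapsto t^2$.

In the same way, Weil restriction along an \'etale algebra $E$ induces a multiplicative map $R_E\colon\KK(E)\to\KK(F)$. For quadratic $K$ we have $R_K(x+y)=R_Kx+R_Ky+\int_Kx\bar y$.

Let $Y_n$, for $n\geq1$, be stacks over a variety $C$, and put $Y=1+\sum\{Y_n\}t^n\in\KK(C)[[t]]$. Consider the stack of finite \'etale subschemes of $C$ equipped with a lift to $\coprod Y_n$, graded by total degree. Its generating series $\Pi(Y)$ is the \emph{Euler product} over $C$ with local factor $Y$.

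\begin{lemma}\label{euler}
We have $\Log\Pi(Y)=\int_C\Log Y$.
\end{lemma}
\begin{proof}
The series $\Pi(Y)$ is obtained by restricting the symmetric powers of $Y-1$ to the configuration spaces of $C$. Hence it depends only on the series $Y$. Taking unions of subschemes gives $\Pi(YY')=\Pi(Y)\Pi(Y')$. If the coefficients of $W$ are classes of stacks, sorting points by their images in $C$ gives $\Pi(\Exp W)=\Exp\int_CW$. Finally, $Y\Exp W'=\Exp W$ for two such series $W,W'$.
\end{proof}

\subsection{Artin classes}
For a finite group $\Gamma$, let $A(\Gamma)$ be its Burnside ring tensored with $\Lambda$. The marks $m_H(X)=|X^H|$ embed it in a product of copies of $\Lambda$. This is an integral extension, so an element is a unit if its marks are. A $\Gamma$-torsor over $F$ gives a homomorphism $A(\Gamma)\to\KK(F)$. A class depending on the torsor is \emph{Artin} if it is given by one element of $A(\Gamma)$, for all $F$ and all torsors.

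If $E$ is the twist of a $\Gamma$-set $X$, then $R_E(\LL^n-1)$ is an Artin unit with marks $\prod_{O\in X/H}(\LL^{n|O|}-1)$. To see this, stratify $(\mathbb A^n)^X$ by supports and use induction. For $n=1$ this is $\{E^\times\}$.

Let $\Gamma$ act on a split simply connected group by pinned automorphisms, and let $G$ be the quasi-split twist by a $\Gamma$-torsor. The Bruhat decomposition shows that $\{G\}$ is an Artin unit.

\begin{proposition}\label{count}
If $\{\B G\}$ is Artin, given by $x\in A(\Gamma)$, then $m_C(x)=m_C(\{G\})^{-1}$ for every cyclic $C\subseteq\Gamma$. In particular $\{\B G\}=\{G\}^{-1}$ if $\Gamma$ is cyclic.
\end{proposition}
\begin{proof}
Take a field extension with group $C$, and spread the equality $\{\B G\}=x$ out over a finitely generated ring. By Chebotarev's theorem, there are arbitrarily large residue fields $\mathbb F_q$ whose Frobenius generates $C$. By Lang's theorem, $\B G$ has $|G(\mathbb F_q)|^{-1}$ points over them. So the two rational functions agree at infinitely many $q$.
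\end{proof}

\subsection{Indicators}
Let $\cP$ be a property of field-valued points of $S$ that is stable under field extension. Let $I_\cP\subseteq\KK(S)$ be the ideal spanned by the stacks all of whose points have $\cP$. An \emph{indicator} of $\cP$ is an element $f\in I_\cP$ whose value is $1$ at every point having $\cP$. Then $(1-f)I_\cP=0$, so $f$ is idempotent and unique. Thus \emph{to compute $fx$ we may assume that $\cP$ holds, and to compute $(1-f)x$ we may discard all strata on which $\cP$ holds}.

Suppose that $\{Y\}\in I_\cP$ agrees with a unit $u$ at all points having $\cP$. Then $\{Y\}/u$ is the indicator. For example, a $\mu_2$-gerbe with Brauer class $\alpha$ has as its class the indicator $g(\alpha)$ of the property ``$\alpha$ is split''. The curve $N_a(x)=b$ has class $\{U_a\}g(a,b)$, and therefore
\begin{equation}\label{intg}
\textstyle\int_bg(a,b)=\LL-1.
\end{equation}
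If $K$ is quadratic and $f$ is the indicator of $\cP$, then $R_K(f)$ is the indicator of ``$\cP$ holds after tensoring with $K$''.

\begin{proposition}\label{orth}
For $p=2,3$ let $X_p$ be an $F$-variety, and let $\cP_p$ be the property ``$X_p$ has a rational point''. Assume that $\cP_p$
\begin{itemize}
\item has an indicator $f_p\in\KK(F)$,
\item descends along all finite field extensions of degree prime to $p$, and
\item holds over every extension of $F$ with procyclic absolute Galois group.
\end{itemize}
Then $(1-f_2)(1-f_3)=0$.
\end{proposition}

Recall that a finite group is hypo-elementary if it has a normal subgroup of prime power order with cyclic quotient. If two finite $\Gamma$-sets have the same marks at all hypo-elementary subgroups, then their permutation lattices are isomorphic over every $\ZZ_\ell$ (Conlon, see \cite[\S81]{CR}). Two such lattices $M,M'$ satisfy $M^m\cong M'^m$ for some $m\geq1$ (Jacobinski \cite{Ja}).

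\begin{proof}
Put $e=(1-f_2)(1-f_3)$.

\emph{Step 1: $P(\LL)e=0$ for some non-zero integer polynomial $P$.} Every element of the absolute Galois group lies in an open subgroup over whose fixed field both properties hold. By compactness, there is a finite Galois extension $\Phi/F$, with group $\Gamma$, such that both hold over $\Phi^C$ for every cyclic $C$. A hypo-elementary $H\subseteq\Gamma$ has a cyclic Sylow $p$-subgroup for $p=2$ or $p=3$. Then $\cP_p$ holds over $\Phi^H$, and so $e\{\Phi^H\}=0$.

Suppose that $e\neq0$ in $\KK(F)\otimes_\Lambda\mathbb Q(\LL)$. Then there is a $\Lambda$-algebra map from $\KK(F)$ to a field containing $\mathbb Q(\LL)$ that sends $e$ to $1$. On $A(\Gamma)$ it is a mark $m_H$. Since $m_H(\Gamma/H)\neq0$, the group $H$ is not hypo-elementary.

Choose $\Gamma$-sets $X,Y$ whose marks differ exactly at the conjugates of $H$. After replacing them by multiples, we have $\ZZ[X]\cong\ZZ[Y]$. The corresponding tori are isomorphic, so
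$$
\prod_{O\in X/H}(\LL^{|O|}-1)=\prod_{O\in Y/H}(\LL^{|O|}-1)\quad\text{in }\mathbb Q(\LL).
$$
The polynomials $\LL^n-1$ are multiplicatively independent. Hence $|X^H|=|Y^H|$, a contradiction.

\emph{Step 2: $e$ is torsion.} Define additive maps $\psi^n$ by $t\frac{d}{dt}\log\Exp(xt)=\sum\psi^n(x)t^n$. They commute with base change, and satisfy $\psi^n(1)=1$ and $\psi^n(\LL x)=\LL^n\psi^n(x)$.

Suppose that all points of a stack $Y$ have $\cP_p$, and that $p\nmid n$. Then all points of $[Y^n/S_n]$ have $\cP_p$, because an \'etale algebra of degree $n$ has a factor of degree prime to $p$. It follows that $(1-f_p)\Exp(xt)$ is a series in $t^p$ for every $x\in I_{\cP_p}$, and so $(1-f_p)\psi^n(x)=0$.

Let $n$ be prime to $6$, and let $f$ be one of the indicators $f_2,f_3,f_2f_3$. We have just seen that $\psi^n(f)=f\psi^n(f)$, and this equals $f\psi^n(1)=f$. Hence $\psi^n(e)=e$, and $P(\LL^n)e=0$. A common complex root of all these polynomials $P(\LL^n)$ is $0$ or a root of unity. They therefore generate the unit ideal of $\Lambda\otimes\mathbb Q$, and $me=0$ for some $m\geq1$.

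\emph{Step 3.} We now have $\Exp(et)^m=1$. If $e\neq0$, map $\KK(F)$ to a field $\Omega$ so that $e\mapsto1$. We obtain a non-constant root of unity $1+t+\cdots$ in $\Omega[[t]]$, which is absurd.
\end{proof}

\subsection{Gerbes and unstable vectors}\label{gerbes}
Consider a gerbe over $F$ that is geometrically the classifying stack of a simply connected group. It gives a Galois action on the Dynkin diagram, hence a quasi-split group, with center $Z$ and maximal torus $T$ in a Borel subgroup. Each fundamental weight has a \emph{Tits algebra} over its field of definition: this is the obstruction to descending the corresponding vector bundle.

\emph{The Galois action and the Tits algebras determine the gerbe.} Indeed, gerbes with a given band are classified by $H^2(F,Z)$ \cite[IV.3.3.3]{Gi}. The Tits algebras give the image in $H^2(F,T)$. The map $H^2(F,Z)\to H^2(F,T)$ is injective because $T/Z$ is quasi-trivial.

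Next, let a split simply connected group $G$ act on $V=V_1\oplus\dots\oplus V_r$, with a non-constant invariant on each summand. Let $\Gamma$ act compatibly on $G$ by pinned automorphisms, and on $V$ permuting the summands. Let $V^{ss}$ be the locus where some invariant of multidegree $(m,\dots,m)$, with $m>0$, does not vanish.

\begin{lemma}\label{unstable}
After twisting by any $\Gamma$-torsor we have
$$
\textstyle\{[\prod_j(V_j\smallsetminus0)/G]\}=\{[V^{ss}/G]\}+\int_{i\in I}\pm\LL^{n_i}\{\B L_i\}.
$$
Here $I$ is a fixed finite $\Gamma$-set of sequences of cocharacters of $T\times\gm^r$, and the $L_i$ are proper standard Levi subgroups of $G$.
\end{lemma}
\begin{proof}
Let $H=G\times\gm^r$ act on $V$, linearized by the product character. Hesselink's stratification \cite{He}, \cite[Section 2]{Ho} is indexed by finitely many dominant cocharacters $\lambda$, and is compatible with $\Gamma$. The stratum of $\lambda$ is $H\times^{P_\lambda}Y_\lambda$. Here $Y_\lambda$ is an affine bundle over the semistable locus of $V^\lambda$, for the Levi subgroup $H_\lambda$ and a character orthogonal to $\lambda$. So this stratum contributes a power of $\LL$ times $\{[(V^\lambda)^{ss}/H_\lambda]\}$.

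Now iterate. The process ends because the successive cocharacters are mutually orthogonal. The strata with $\lambda$ central are those where a given set of components vanishes and the rest is semistable. Thus the terms in which all cocharacters are central form the inclusion--exclusion formula for $\prod(V_j\smallsetminus0)$. Multiplying by the class of the twisted $\gm^r$ gives the statement.
\end{proof}

The quotient of $L_i$ by its derived group $L_i'$ is a quasi-trivial torus. Hence $\{\B L_i\}=\{\B L_i'\}/\{L_i/L_i'\}$, where $L_i'$ is quasi-split and simply connected.

\section{The class of $\B G$ for $G=\SU_n,\Spin_n$}\label{classical}

\subsection{The class of $\B\SU_n$}
Let $s_n(b)$ be the class of the stack of hermitian spaces of dimension $n$ over $K_a$, with an isometry between the determinant and $\langle b\rangle$. Thus $s_n(1)=\{\B\SU_n\}$.

\begin{proposition}\label{su}
The class $s_n(b)$ is a combination of $1$ and $g(a,b)$ with coefficients in $\Lambda[\eps_a]$. In particular $\{\B\SU_n\}=\{\SU_n\}^{-1}$ for the quasi-split group.
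\end{proposition}
\begin{proof}
We have $s_0(b)=\{U_a\}g(a,b)$ and $s_1(b)=1$. Sorting unimodular vectors by their length gives, for $n\geq2$,
$$
\textstyle R_{K_a}(\LL^n-1)\,s_n(b)=\int_cs_{n-1}(b/c)+\LL^{3-2n}s_{n-2}(b).
$$
Conclude by induction, using \eqref{intg} and Proposition \ref{count}.
\end{proof}

\subsection{The class of $\B\Spin_n$}
Let $w(q)$ be the Hasse invariant of a quadratic form $q$, and put
$$
\Theta_n(d,\alpha)=\int_{q\in\B\mathrm O_n}\{K_{d\det q}\}\,g(w(q)+\alpha).
$$
Then $\Theta_n(d,0)$ is the class of $\B G$ for the quasi-split group $G=\Spin\langle1,\dots,1,d\rangle$. Also, $\Theta_8(1,\alpha)$ is the class of the gerbe of inner type $D_4$ with Tits algebras $0,\alpha,\alpha$.

\begin{theorem}\label{spin}
The class $\Theta_n(d,0)$ is Artin, so the formula $\{\B G\}=\{G\}^{-1}$ holds for these groups when $n\geq3$. Moreover $\int_c\Theta_n(1,(\kappa,c))$ is an element of $\Lambda$ independent of $\kappa$.
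\end{theorem}

We first need to integrate over a generic quaternion algebra. Let $\alpha$ be a $\mu_2$-gerbe over $F$. An \emph{$\alpha$-space} is a vector bundle $V$ on $\alpha$ on which $\mu_2$ acts by the sign. Endomorphisms of $V$ and bilinear forms on $V$ form ordinary vector spaces. An $\alpha$-space of rank $n$ exists if and only if $\operatorname{ind}\alpha$ divides $n$, and it is then unique. The class $f_n$ of the stack of $\alpha$-spaces of rank $n$ with an automorphism is the indicator of this property.

Consider the generating series, by rank, of the stacks of $\alpha$-spaces equipped with the following data.
\begin{itemize}
\item $Z$: an endomorphism.
\item $\Nil$: a nilpotent endomorphism.
\item $H$: a symmetric form.
\item $O$: two symmetric forms, the first one non-degenerate.
\item $P_+$: two non-degenerate symmetric forms.
\item $P_-$: a symmetric and an alternating form, both non-degenerate.
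\end{itemize}

\begin{lemma}\label{mehler}
We have
$$
O=\frac{Z(\LL t)}{H(t)},\quad
P_+=\frac{\Nil(t)Z(\LL t)}{H(t)^2\Nil(\LL t^2)},\quad
P_-=\frac{\Nil(t)Z(t)}{H(t)H(t/\LL)\Nil(t^2)}.
$$
\end{lemma}
\begin{proof}
It is enough to check this after multiplying by each idempotent $f_d-f_{d/2}$, where $d$ is a power of $2$ and $f_{1/2}=0$. So we may assume that there is an $\alpha$-space $V_0$ of rank $d$, and discard every stratum that carries an $\alpha$-space of rank not divisible by $d$. We can then count as over a division algebra of class $\LL^{d^2}$.

Put $q=\LL^{-d^2}$, $z=t^d$ and $p_\pm=\LL^{d(d\pm1)/2}$, and write $(x)_m=\prod_{i=0}^{m-1}(1-q^ix)$. The group $\operatorname{Aut}V_0^m$ has class $q^{-m^2}(q)_m$. Grassmannians are given by Gaussian binomials in $q^{-1}$. The symmetric and the alternating forms on $V_0^m$ have classes $q^{-\binom m2}p_\pm^m$. By M\"obius inversion on the radical, the non-degenerate ones have class
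$$
(-1)^mq^{-\binom m2}h_m(-p_\pm),\qquad\text{where } h_m(x)=\sum_j\binom mj_qx^j.
$$
Euler's identities and the Fitting decomposition $Z=\Nil/(1-z)$ give
$$
Z=1/(z)_\infty,\quad\Nil=1/(qz)_\infty,\quad H(t)=(-qp_+z)_\infty,\quad H(t/\LL)=(-qp_-z)_\infty.
$$
The $h_m$ are the Rogers--Szeg\H{o} polynomials. They satisfy \cite[Chapter 3, Examples]{An}
$$
\sum_m\frac{h_m(x)u^m}{(q)_m}=\frac1{(u)_\infty(xu)_\infty},\qquad
\sum_m\frac{h_m(x)h_m(y)u^m}{(q)_m}=\frac{(xyu^2)_\infty}{(u)_\infty(xu)_\infty(yu)_\infty(xyu)_\infty}.
$$
The series $O$ is the first sum with $x=-p_+$ and $u=-qp_+z$. The series $P_\pm$ is the second sum with $x=-p_+$, $y=-p_\pm$ and $u=qz$. Since $qp_+p_-=1$ and $qp_+^2=\LL^d$, the formulas follow.
\end{proof}

Define $\ell(t)=\sum\ell_n(\alpha)t^n=\Log\Nil$. Note that $g(\alpha)=(\LL-1)\ell_1(\alpha)$.

\begin{lemma}\label{recursion}
We have
$$
\int_{a,b}\ell_n(\alpha+(a,b))=\LL(\LL^n+\LL^{-n}-2)\,\ell_n(\alpha)+(\LL^2+1-\LL^{1+2n}-\LL^{1-2n})\,\ell_{2n}(\alpha).
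$$
Moreover $\int_b\ell_n((a,b))$ is $1$ for $n=1$ and $0$ for $n>1$.
\end{lemma}
\begin{proof}
Primary decomposition of an operator, followed by Jordan decomposition, turns each of the series below into an Euler product. We apply Lemma \ref{euler} each time.

First, $\Log Z=\LL\ell$. Next, $O$ and $P_+$ classify self-adjoint operators, arbitrary and invertible respectively. They are Euler products over $\mathbb A^1$ and $\gm$ with the same constant local factor. So $(\LL-1)\Log O=\LL\Log P_+$, and Lemma \ref{mehler} turns this into
\begin{equation}\label{logH}
(\LL+1)\Log H=\LL\big(\ell(t)+\ell(\LL t)-\ell(\LL t^2)\big).
\end{equation}

Let $\Upsilon_a$ be the series of non-degenerate hermitian $\alpha$-spaces over $K_a$ with a nilpotent self-adjoint operator, and write $\Log\Upsilon_a=\sum\upsilon_n(a)t^n$. If $a$ is a square then $\Upsilon_a=\Nil$. The series $P_-$ classifies invertible skew-adjoint operators $x$. Where $x^2-a$ is nilpotent, the semisimple part of $x$ makes the space hermitian over $K_a$. Thus
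\begin{equation}\label{logP}
\textstyle\Log P_-=\sum_nt^{2n}\int_a\upsilon_n(a).
\end{equation}

Now fix $a$, and consider $\alpha$-spaces $V$ over $K_a$ with either a semilinear automorphism $y$ or a non-degenerate sesquilinear form. Both kinds of structure are torsors under the special group $\operatorname{Aut}V$. So both stacks have the series $\sum R_{K_a}(f_n)t^n$.

Decompose the first stack by the eigenvalues $b$ of $y^2$. The semisimple part of $y$ and $K_a$ generate the algebra $(a,b)$. Hence the local factor is $\Nil$ for the class $\alpha+(a,b)$.

Decompose the second stack by the eigenvalues of the operator that compares the form with its conjugate transpose. These are points of $U_a$. By Hilbert's Theorem 90, we can rescale the form to make a given eigenvalue equal to $1$. The form is then $h+\sqrt a\,h'$, with $h,h'$ hermitian, $h$ non-degenerate and $h^{-1}h'$ nilpotent. Hence the local factor is $\Upsilon_a$. We conclude that
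$$
\textstyle\sum_nt^n\int_b\ell_n(\alpha+(a,b))=\Log\sum_nR_{K_a}(f_n)t^n=(\LL+1-\{K_a\})\Log\Upsilon_a.
$$
For $\alpha=0$ the middle term is $t$, which proves the last assertion. In general, integrating over $a$ gives
$$
\textstyle\int_{a,b}\ell_n(\alpha+(a,b))=(\LL+1)\int_a\upsilon_n(a)-(\LL-1)\ell_n.
$$
By \eqref{logP}, \eqref{logH} and Lemma \ref{mehler}, the first term on the right is
$$
(\LL+1)^2\ell_{2n}-(\LL+1)\ell_n-\LL(1+\LL^{-2n})\big((1+\LL^{2n})\ell_{2n}-\LL^n\ell_n\big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{spin}]
Let $\Phi(q)$ depend only on the Witt class of $q$, as the integrand of $\Theta_n$ does. Sorting non-zero vectors by their length gives
$$
(\LL^n-1)\int_{\B\mathrm O_n}\Phi(q)=\int_a\int_{\B\mathrm O_{n-1}}\Phi(\langle a\rangle\perp q)+\LL^{2-n}\int_{\B\mathrm O_{n-2}}\Phi(q),
$$
where the last term is absent for $n=1$. So $\Theta_n(d,\alpha)$ is a $\Lambda$-combination of the integrals of $\Phi(\langle a_1,\dots,a_r\rangle)$ over $\gm^r$.

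For $r=0$ we get $\{K_d\}g(\alpha)$. For $r>0$, use the double cover $K_{d\det q}$ to eliminate $a_r$. We get $\LL-1$ times the integral over $\gm^{r-1}$ of
$$
\textstyle g\big(\alpha+\sum_{i<j<r}(a_i,a_j)+(a_1\cdots a_{r-1},d)\big).
$$
Make a monomial change of coordinates that puts this alternating form in standard shape modulo $2$, and multiply some coordinates by $d$. The Brauer class becomes $\alpha+\sum_{i\leq m}(x_i,y_i)$, possibly plus $(d,c)$, where $x_i,y_i,c$ are distinct coordinates.

By Lemma \ref{recursion}, integrating over all the $x_i,y_i$ gives a fixed $\Lambda$-combination of the $\ell_j(\alpha)$, or of the $\ell_j(\alpha+(d,c))$. Both statements now follow from the last assertion of that lemma (which for $a=1$ also computes $\ell_j(0)$), and from Proposition \ref{count}.
\end{proof}

\section{The class of $\B G$ for $G$ of type $D_4$ and $F_4$}

Let $J$ be the split Albert algebra of hermitian $3\times3$ octonion matrices. The stabilizer of the diagonal subalgebra in $F_4=\operatorname{Aut}J$ is $\Spin_8\rtimes S_3$. Twisting $\Spin_8$ by the $S_3$-torsor $\widetilde E$ of a cubic \'etale algebra $E$ gives the quasi-split group $G_E$ of type $D_4$. Let $D=K_d$ be the discriminant algebra of $E$, and put
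$$
\rho=\{\widetilde E\}-2\{E\}-\{D\}+2.
$$
The marks of $\rho$ vanish at the cyclic subgroups, and $m_{S_3}(\rho)=2$.

\subsection{The trialitarian groups}

\begin{theorem}\label{triality}
For every cubic \'etale algebra $E$ we have
$$
\{\B G_E\}=\{G_E\}^{-1}-\frac{\LL^2(\LL^2-1)(\LL^8-1)}{(\LL^{18}-1)(\LL^{24}-1)}\,\rho.
$$
\end{theorem}

Put $\delta=m_{S_3}-m_{C_3}$. By Proposition \ref{count}, we have to show that $\{\B G_E\}$ is Artin and to compute its $\delta$. We describe everything for $G=\Spin_8$, equivariantly for $S_3$. Classes are taken after twisting by $E$.

Let $V\subset J$ be the space of off-diagonal entries $(x_1,x_2,x_3)$. We have invariants $q_i=n(x_i)$ and $\tau=\operatorname{tr}(x_1x_2x_3)$. Put $\Delta=\tau^2-4q_1q_2q_3$. If $q_1q_2\neq0$, then over $\bar k$ the group $G$ moves $x_1,x_2$ to scalars, with stabilizer $G_2$. The imaginary part of $x_3$ then has norm $-\Delta/4q_1q_2$.

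So the general fiber of the surjection $(q,\tau)\colon V\to\mathbb A^4$ is an orbit, and these four functions generate the invariants. Consequently $V^{ss}$ is the disjoint union of
$$
V'=\{\Delta=0,\ \tau\neq0\}\quad\text{and}\quad V''=\{\Delta\neq0\}.
$$

\begin{lemma}\label{Vprime}
We have $\{[V'/G]\}\in\Lambda\cdot\{E^\times\}$.
\end{lemma}
\begin{proof}
The image of $V'$ under $(q,\tau)$ is isomorphic to $E^\times$, through $\tau/2q$. Up to the action of $G$ and rescaling of the $x_i$, a point of $V'$ has the form $(1+y,1+y,1+y)$. Here $y$ lies in the null cone $\mathcal N$ of the imaginary octonions, and is unique up to $G_2$. The group $S_3$ acts on $y$ by the sign. Every gerbe of type $G_2$ is $\B G_2$, so the fibers of $[V'/G]\to E^\times$ are $[\mathcal N/G_2]$. The class of this stack lies in $\Lambda$, by Lemma \ref{unstable} and the formula for $\{\B G_2\}$ in \cite{PT}.
\end{proof}

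\begin{lemma}\label{Vsecond}
The class $\{[V''/G]\}$ is Artin, with $\delta=2(\LL^3-\LL)(\LL-\LL^9)/(\LL^{18}-1)$.
\end{lemma}
\begin{proof}
Hermitian matrices with entries in $k\times k$ form a Jordan subalgebra $M_3\subset J$. Its stabilizer $N$ in $G$ is an extension of $\overline N=T\rtimes\ZZ/2$ by $\SL_3$. Here $T$ is the diagonal torus of $\mathrm{PGL}_3$, and $\ZZ/2$ acts on $M_3$ by transposition. On $W=V\cap M_3$ put $z=w_{12}w_{23}w_{31}$ and $\bar z=w_{21}w_{32}w_{13}$. Then $\tau=z+\bar z$ and $\Delta=(z-\bar z)^2$. The open subset $W''=W\cap V''$ is an $\overline N$-torsor over $\{\Delta\neq0\}\subset\mathbb A^4$.

We claim that $G\times^NW''\cong V''$. For $w\in W$, the map $\operatorname{Lie}G/\operatorname{Lie}N\to V/W$, $\xi\mapsto\xi w$, is an $\SL_3$-map between two copies of $(k^3\oplus k^{3*})^{\oplus3}$. It is given by two $3\times3$ matrices linear in $w$. Their determinants are non-zero cubics. They vanish on $z=\bar z$, where the general stabilizer is $G_2$, so they are multiples of $z-\bar z$. Hence our map is \'etale. It is birational, so it is an open immersion.

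Its source is affine, so the complement of the image is a $G$-stable divisor, defined by an invariant. Since the image meets every fiber of $(q,\tau)$, the divisor is empty. This proves the claim.

A point of the twisted stack $\B\overline N$ consists of a quadratic algebra $K'$ and a $K'$-algebra $B$ of degree $3$ with unitary involution, whose space $B^+$ of symmetric elements contains $E$. The fiber of $\B N\to\B\overline N$ is $\B\SU(B)$, by the second Tits construction \cite[\S39]{KMRT}. It is the quotient by $B^\times$ of the variety $\Nrd u=N_{K'}(\mu)\neq0$ in $B^+\times K'$. Scaling $(u,\mu)$ by $c$ multiplies $\Nrd u/N_{K'}(\mu)$ by $c$. So the fiber has class
$$
\beta=\frac{\{B^+\cap B^\times\}\{K'^\times\}}{(\LL-1)\{B^\times\}}.
$$
Let $h$ be the indicator of ``$B$ is split'', and put $\eps'=\{K'\}-1$. A non-zero singular element splits an algebra of degree $3$. Therefore $\beta=h\beta_1+(1-h)\beta_2$, where
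$$
\beta_1=\{\SU_3\}^{-1},\qquad\beta_2=\frac{\LL-\eps'}{\LL^9-\eps'}.
$$
Write $\beta_i=\beta_i^++\beta_i^-\eps'$ with $\beta_i^\pm\in\Lambda$. Then $\beta_2^-=(\LL-\LL^9)/(\LL^{18}-1)$.

A non-zero $w\in W\smallsetminus W''$ also splits $B$. Indeed, either $\det w=2z=0$, or $w$ is the off-diagonal part of a unique matrix of rank one. Thus
\begin{equation}\label{twoterms}
\{[V''/G]\}=\int_{\Delta\neq0}\beta_1+(\LL^6-1)\int_{\B\overline N}(1-h)(\beta_2-\beta_1).
\end{equation}

For a quadratic algebra $K$, the torus $\{N_E(q)=N_K(\zeta)\neq0\}$ has class $\{E^\times\}\{K^\times\}/(\LL-1)$, again by scaling. In the first term of \eqref{twoterms} we have $K'=K_{d\Delta}$. The locus $\Delta=0$ has class $\LL^3$. The double cover $\Delta=ds^2$ of $\mathbb A^4$ is the variety $N_E(q)=N_D(\zeta)$, with class
$$
\{E^\times\}\{D^\times\}/(\LL-1)+(\LL^3-\{E^\times\})(\LL^2-\{D^\times\}).
$$
The marks of $\{E^\times\}$ at $C_3$ and $S_3$ are both $\LL^3-1$, and $\delta\{D^\times\}=2(\LL-1)$. So the first term is Artin, with $\delta=2(\LL^3-\LL)\beta_1^-$.

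For the second term, first fix $K'$. Let $K''$ be the product of $K'$ and $D$ in $H^1(F,\ZZ/2)$, and put
$$
\theta(K)=\frac{\{E^\times\}\{K^\times\}}{(\LL-1)\{(E\otimes K)^\times\}}.
$$
The twist of $W$ is $E\otimes K''$. The twist of $T$ is the kernel of the map $(q,z)$ from $(E\otimes K'')^\times$ onto the torus $N_E(q)=N_{K''}(z)$. So $\{\B T\}=\theta(K'')$.

The preimage $\widehat T$ of $T$ in $\mathrm{GU}_3$ is the kernel of $(E\otimes K')^\times\times\gm\to E^\times$, $(x,c)\mapsto x\bar x/c$. The gerbe $\B\widehat T\to\B T$ of splittings of $B$ has class $h/\{K'^\times\}$. So $\int_{\B T}h=\theta(K')$.

It remains to integrate $(\LL^6-1)(\theta(K'')-\theta(K'))(\beta_2-\beta_1)$ over $K'\in\B(\ZZ/2)$. This operation sends an $(S_3\times\ZZ/2)$-set to its quotient by $\ZZ/2$, so the result is Artin. To compute $\delta$ we only need the marks at subgroups containing $C_3$. There $\theta(K')$ agrees with $(\LL-\eps')/(\LL^3-\eps')$, and likewise for $K''$ and $\eps''=\{K''\}-1$. Hence $(\LL^6-1)(\theta(K'')-\theta(K'))$ agrees with $(\LL^3-\LL)(\eps'-\eps'')$.

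Now $\int\eps'=\int\eps''=0$, $\int\eps'\eps''=\{D\}-1$ and $\delta\{D\}=-2$. So the second term has $\delta=2(\LL^3-\LL)(\beta_2^--\beta_1^-)$. Adding the two terms proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triality}]
Apply Lemma \ref{unstable} to $V$. The Levi terms are Artin by Proposition \ref{su}. They have $\delta=0$: a cocharacter fixed by $C_3$ is fixed by $S_3$, and a proper $S_3$-stable Levi subgroup is special, with equal marks at $C_3$ and $S_3$.

The left-hand side is $R_E(\LL^8-1)\{\B G_E\}$. Its first factor is a unit, with marks $\LL^{24}-1$ at $C_3$ and $S_3$. By Lemmas \ref{Vprime} and \ref{Vsecond}, the class $\{\B G_E\}$ is Artin, with
$$
\delta=-\frac{2\LL^2(\LL^2-1)(\LL^8-1)}{(\LL^{18}-1)(\LL^{24}-1)}.
$$
Since $\delta\{G_E\}=0$, Proposition \ref{count} shows that both sides of the formula have the same marks.
\end{proof}

\subsection{The class of $\B F_4$}

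\begin{proposition}\label{f4}
We have $\{\B F_4\}=\{F_4\}^{-1}$.
\end{proposition}
\begin{proof}
Let $V\subset J$ be the space of elements of trace zero. An element is semistable if its characteristic polynomial is not $s^3$. By Lemma \ref{unstable}, Theorem \ref{spin} and Proposition \ref{count}, it is enough to show that $\{[V^{ss}/F_4]\}\in\Lambda$.

An element with a double eigenvalue is given by that eigenvalue, a primitive idempotent, and a null vector in the $9$-dimensional representation of the stabilizer $\Spin_9$. These elements contribute $(\LL-1)(\{\B\Spin_9\}+\LL^{-7}\{\B\Spin_7\})\in\Lambda$.

Over a separable polynomial with algebra $E$, the fiber is $\B G_E$, whose class is Artin. The covers of the space of separable cubics of trace zero attached to the subgroups $1,C_2,C_3,S_3$ have classes $(\LL-1)(\LL-2)$, $(\LL-1)^2$, $\LL^2-\LL$ and $\LL^2-\LL$. So the integral of an Artin class lies in $\Lambda$.
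\end{proof}

\section{The class of $\B G$ for $G$ of type $E_6$ and $E_7$}

\subsection{General setup}
The group $E_6$ is the stabilizer of the cubic norm $\Nm$ of $J$. Let $\sigma$ be the inverse adjoint for the trace form. It is an involution of $E_6$ with fixed group $F_4$. Twisting by $K=K_\kappa$ through $\sigma$ gives the quasi-split group $G$ of type $E_6$, which is split if $K$ is. In this section ``Artin'' refers to $K$.

\begin{theorem}\label{e67}
We have $\{\B G\}=\{G\}^{-1}$ and $\{\B E_7\}=\{E_7\}^{-1}$.
\end{theorem}

The cubic form of an $E_6$-torsor is similar to the norm of an Albert algebra \cite[\S3]{Ga}. Call the torsor \emph{reduced} if this form has a non-trivial zero. Equivalently, the torsor reduces to the parabolic subgroup $P$ whose Levi subgroup $M$ has type $D_4$. This property descends along extensions of degree prime to $3$, since it is detected by the mod $3$ invariant of Albert algebras \cite[\S40]{KMRT}.

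Let $X\subset\mathbb P(J)$ be the variety of elements of rank one, let $Y=E_6/P$, and let $\mathcal F$ be the full flag variety. They have classes $[X],[Y],[\mathcal F]$ in $\KK(\B E_6)$. The indicator of ``the torsor is trivial'' is $f_0=[\mathcal F]/\{\mathcal F\}$.

For a reduced torsor, each $P$-orbit in $X$ or $Y$ is an affine bundle over a flag variety of the twisted $M$. If that flag variety is not a point, then its points reduce the torsor to a special group, and so trivialize it. The remaining orbits are affine spaces. They have dimensions $0,8,16$ in $X$, and $0,8,8,16,16,24$ in $Y$. It follows that ``reduced'' has an indicator $f$, and that
\begin{equation}\label{XY}
\begin{aligned}
{}[X]&\in(1+\LL^8+\LL^{16})f+\Lambda f_0,\\
[Y]&\in(1+\LL^8)(1+\LL^8+\LL^{16})f+\Lambda f_0.
\end{aligned}
\end{equation}
Let $\mathbf f=R_K(f)\in\KK(\B G)$ be the indicator of ``reduced over $K$''. We will show that $\int_{\B G}(1-\mathbf f)$ and $\int_{\B G}\mathbf f$ are both Artin.

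\subsection{Torsors that are not reduced}

\begin{lemma}\label{division}
The class $\int_{\B G}(1-\mathbf f)$ is Artin.
\end{lemma}
\begin{proof}
First we check that $\eta=\int_{\B F_4}(1-f)$ lies in $\Lambda$. The group $F_4$ has two orbits on $X$, whose stabilizers are $\Spin_9$ and a parabolic subgroup. So $\int_{\B F_4}[X]\in\Lambda$. An Albert algebra with split norm is split. Hence on $\B F_4$ the element $f_0$ is a multiple of the class of the full flag variety of $F_4$, and $\int_{\B F_4}f_0\in\Lambda$. Now use \eqref{XY} and Proposition \ref{f4}.

Let $E_6\times\gm$ act on $J\oplus J$ by $(x,y)\mapsto(\lambda gx,\lambda^{-1}\sigma(g)y)$. Twisting by the exchange of the summands gives a representation $V=J\otimes K$ of $H=G\times U_\kappa$. On the locus $V^\times$ where $x$ and $y$ are invertible, consider the monic cubic
$$
\chi(s)=\Nm(x)\Nm(sx^{-1}-y).
$$
It is invariant and symmetric in $x,y$, so it is defined over the ground field.

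After multiplying by $1-\mathbf f$, the relative class of $V^\times$ over $\B H$ is $R_K(\LL^{27}-1)$. A multiple root $c$ of $\chi$ is rational, and $cx^{-1}-y$ is singular. So either this element is zero or the torsor is reduced. We are left with two strata: $V_1$, where $y=cx^{-1}$ for some $c$, and $V_2$, where $\chi$ is separable.

Let $\mu=U_\kappa[3]$. It is the kernel of the isogeny $u\mapsto u^2/\bar u$ of $K^\times$, so $\{\B\mu\}=1$. The fiber of $[V_1/H]$ over $c$ is a gerbe with band $F_4\times\mu$. Its class in $H^2(F,\mu)$ is killed by $3$ and split by $K$, so the gerbe is $\B F_4\times\B\mu$. On it $\mathbf f=f$. Thus $V_1$ contributes $(\LL-1)\eta$.

The fiber of $[V_2/H]$ over $\chi$ is a gerbe with geometric stabilizer $\Spin_8\times\mu_3$. Let $E=F[s]/\chi$. The equation $w\bar w=s$, for $w\in E\otimes K$, defines a torsor under $R_EU_\kappa$. Its class divided by $\{R_EU_\kappa\}$ is the indicator $\mathbf g$ of ``$(\kappa,s)$ is split over $E$''. This property descends along extensions of odd degree.

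A field containing $\sqrt{-1}$ with procyclic Galois group has cohomological dimension at most $1$. Over it, quaternion algebras and $E_6$-torsors are trivial. So Proposition \ref{orth} applies at every point of $[V_2/H]$, and gives
$$
1-\mathbf f=(1-\mathbf f)\,\mathbf g.
$$

We may therefore assume that a solution $w$ exists. Consider the gerbe of Albert algebras $J'$ with an element $j$ of characteristic polynomial $\chi$. Embed $F_4\times\mu$ in $H$, with $\mu$ acting trivially on $V$. The vector $w(j)\in J'\otimes K$ has polynomial $\chi$. This defines a morphism from the product of that gerbe with $\B\mu$ to our fiber. It is an isomorphism on stabilizers, hence an equivalence. So $V_2$ contributes $\int(1-f)\mathbf g$, taken over the pairs $(J',j)$ with $j$ invertible and separable.

View such a pair as a cubic \'etale subalgebra $E\subset J'$ together with a generator $j\in E^\times$. Up to strata on which $J'$ is reduced, the non-generators are the scalars. The integral of $\mathbf g$ over $E^\times$ is $\{(E\otimes K)^\times\}/\{R_EU_\kappa\}=\{E^\times\}$. Over the scalars it is $\LL-1$, by \eqref{intg}. We can thus replace $\mathbf g$ by $1$. In a division algebra every non-scalar $j$ is invertible and separable, so $V_2$ contributes $(\LL^{27}-\LL)\eta$. Altogether
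$$
\frac{R_K(\LL^{27}-1)}{\{U_\kappa\}}\int_{\B G}(1-\mathbf f)=(\LL^{27}-1)\eta.\qedhere
$$
\end{proof}

\subsection{Reduced torsors}
Take for $M$ the stabilizer of the three diagonal lines of $J$. Then $M=(\Spin_8\times\gm^2)/\mu_2^2$, and $\sigma$ centralizes $\Spin_8$ and inverts $\gm^2$. Let $M_K\subset G$ be the corresponding twist.

\begin{lemma}\label{levi}
The class $\{\B M_K\}$ is Artin.
\end{lemma}
\begin{proof}
We have $M_K/\Spin_8=U_\kappa^2$ and $\B U_\kappa=[\gm/K^\times]$. The fiber of $\B M_K$ over $(b_1,b_2)$ is the gerbe of inner type $D_4$ with Tits algebras
$$
Q_1=(\kappa,b_1),\quad Q_2=(\kappa,b_2),\quad Q_3=(\kappa,b_1b_2).
$$
Let $\mathscr D$ be its class, and put $g_i=g(Q_i)$. We must show that $\int_{b_1,b_2}\mathscr D$ is Artin. By Theorem \ref{spin} and \eqref{intg}, we have $\int g_1\mathscr D\in\Lambda$.

\emph{Step 1: reduction to type $A_3$.} The first vector representation gives a quadratic $Q_1$-space $\mathcal V$ of rank $8$ on the gerbe. Let $\mathcal U$ be the $Q_1$-space of rank $2$. An element $v$ of the rank $16$ vector bundle $\operatorname{Hom}(\mathcal U,\mathcal V)$ induces a symmetric form on $\mathcal U$, that is, a pure quaternion $p\in Q_1$. After multiplying by $1-g_1$, a non-zero $v$ is injective, and $p$ is zero or invertible.

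If $p=0$, the stabilizer is $\SL_2\times\SL_2$ up to a unipotent group, with Tits algebras $Q_2,Q_3$. We have $\{\B\SL_1(Q_i)\}=(\LL-1)/\{Q_i^\times\}\in\Lambda+\Lambda g_i$. The product of two distinct $g_i$ is $g_1g_2$. So this stratum integrates to an element of $\Lambda$.

If $p^2=a\neq0$, the stabilizer is $\Spin_6=\SL_4$. We get the gerbe of type $A_3$ attached to $K_a$, with Tits algebras $Q_2\otimes K_a$ and $Q_1$. Call its class $\mathscr S$. It remains to integrate $(1-g_1)\mathscr S$ over $b_1,b_2,p$.

Write $p=x\sqrt\kappa+yj$, with $y\in K$ and $j^2=b_1$. Then $a=\kappa x^2+b_1N_\kappa(y)$. If $y=0$, then $K_a\cong K$ splits $Q_2$, and the integral is Artin by Proposition \ref{su}. If $y\neq0$ and $N_\kappa(y)=0$, then $Q_1$ is split and there is no contribution.

If $N_\kappa(y)\neq0$, use $a$ as a coordinate in place of $b_1$. Then
$$
Q_1=(\kappa,a-\kappa x^2)=(a,b),\qquad\text{where } b=(\kappa x)^2-a\kappa\neq0.
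$$
Put $c=b_2$ and $g=g(a,b)$. For fixed $a,c$, the integrand $(1-g)\mathscr S$ depends only on $b$ modulo squares, and it vanishes when $b$ is a square. So, up to a factor $\LL-1$, we may replace the variable $x$ by $\nu\in K_{a\kappa}^\times$, with $b=N_{a\kappa}(\nu)$. We are reduced to showing that
\begin{equation}\label{goal}
\textstyle\int_a\int_{c,\nu}(1-g)\mathscr S
\end{equation}
is Artin.

Let $A$ be the ring of Artin classes for the pair $(K_\kappa,K_a)$. Let $h$ be the indicator of ``$B=(\kappa,c)\otimes K_a$ is split''. We record two integrals:
\begin{equation}\label{basic}
\int_{\mu\in K_u^\times}g(v,N_u\mu)\in A\quad(u,v\in\{\kappa,a,a\kappa\}),\qquad\int_ch\in A.
\end{equation}
The first is the class of $\{N_u=N_v\neq0\}$ divided by $\{U_v\}$, and the form $N_u-N_v$ is isotropic of discriminant $uv$. For the second, $\{R_{K_a}U_\kappa\}\int_ch$ is the class of the torus of elements of $(K\otimes K_a)^\times$ whose norm to $K_a$ is a scalar. This torus is $(K_\kappa^\times\times K_{a\kappa}^\times)/\gm$.

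\emph{Step 2: diagonalization.} Give $B$ the tensor product of the two conjugations. By \S\ref{gerbes} and \cite[10.36]{KMRT}, our gerbe is the quotient by $\GL_2(B)$ of the variety
$$
\Nrd u=bN_a(\mu)\neq0,\qquad u=\begin{pmatrix}u_1&r\\ \bar r&u_2\end{pmatrix}\text{ hermitian},\quad\mu\in K_a.
$$
On the hermitian elements of $B$, the reduced norm is the quadratic form
$$
\varphi=N_{a\kappa}(w)-ac\,N_\kappa(z).
$$
Let $\Xi(b)$ be the class of the variety $\varphi(u_1)\varphi(u_2)=bN_a(\mu)\neq0$.

After multiplying by $1-h$, the class of $\GL_2(B)$ is a unit of $A$, and $u_1$ is zero or invertible. If $u_1=0$, then $b$ is a norm from $K_a$, so this stratum is killed by $1-g$. If $u_1$ is invertible, replacing $u_2$ by its Schur complement gives $\LL^8\Xi(b)$.

On the other hand, $h\mathscr S\in h(A+Ag)$ by Proposition \ref{su}. The same is true of $h\,\Xi(b)$. Indeed, if $B$ is split then $\varphi\cong\langle1,-1\rangle\perp\lambda N_a$ for some $\lambda$. So $\{\varphi=v\}=\LL^2(\LL-1)+\LL\{U_a\}g(a,\lambda v)$ for $v\neq0$, and we integrate over $v$ with \eqref{intg}.

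Thus $(1-g)\mathscr S$ is an $A$-combination of $1,g,h,gh$ and
$$
(1-g)\Xi(b)=\Xi(b)-g\,\Xi(1).
$$
Here $g$ does not depend on $c$, while $h$ and $\Xi(1)$ do not depend on $\nu$. In view of \eqref{basic}, it remains to understand $\int_c\Xi(1)$ and $\int_{c,\nu}\Xi(b)$.

\emph{Step 3: integration over $c$.} Rescale $\mu$ by $\varphi(u_1)$. The equation of $\Xi(b)$ becomes $\varphi(u_2)=\gamma\varphi(u_1)\neq0$, with $\gamma=bN_a(\mu)$ and $\mu\in K_a^\times$. We may add the locus $\varphi(u_1)=\varphi(u_2)=0$, whose class lies in $A+Ah$. The equation then reads $P_1=acP_2$, with
$$
P_1=N_{a\kappa}(w_2)-\gamma N_{a\kappa}(w_1),\qquad P_2=N_\kappa(z_2)-\gamma N_\kappa(z_1).
$$
As $c$ varies in $\gm$, its solutions have class
\begin{equation}\label{linear}
\{P_1\neq0\}\{P_2\neq0\}+(\LL-1)\{P_1=0\}\{P_2=0\}.
\end{equation}
The $P_i$ are norm forms of quaternion algebras. So \eqref{linear} is a $\Lambda$-combination of $1$, $g(a\kappa,\gamma)$, $g(\kappa,\gamma)$ and the product of the last two.

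For $b=1$ both indicators equal $g(\kappa,N_a\mu)$, and $\int_c\Xi(1)\in A$ by \eqref{basic}. For $b=N_{a\kappa}(\nu)$ we have
$$
g(a\kappa,\gamma)=g(\kappa,N_a\mu),\qquad g(a\kappa,\gamma)g(\kappa,\gamma)=g(\kappa,N_a\mu)\,g(a,N_{a\kappa}\nu).
$$
By \eqref{basic}, the integrals of these over $\mu,\nu$ lie in $A$. The integral of $g(\kappa,\gamma)$ is $\mathscr T/\{U_\kappa\}$, where $\mathscr T$ is the class of the torus
$$
N_\kappa(x)N_a(y)=N_{a\kappa}(w)\neq0.
$$
So the inner integral of \eqref{goal} lies in $A+A\mathscr T$.

\emph{Step 4: integration over $a$.} The ring $A$ is spanned over $\Lambda[\eps_\kappa]$ by $1,\{K_a\},\{K_{a\kappa}\}$, and each of these has integral $\LL-1$. Both $\{K_a\}\mathscr T$ and $\{K_{a\kappa}\}\mathscr T$ lie in $A$, because a split norm can be solved for one coordinate. Only $\int_a\mathscr T$ remains.

Add the locus $N_a(y)=N_{a\kappa}(w)=0$, whose class lies in $A$. With $n=N_\kappa(x)\neq0$, the equation reads
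$$
ny_1^2-w_1^2=a\,(ny_2^2-\kappa w_2^2).
$$
As in \eqref{linear}, for fixed $x$ we obtain a $\Lambda$-combination of $1$, $\{K_n\}$, $\{K_{n\kappa}\}$ and $\{K_n\}\{K_{n\kappa}\}=\{K_n\}\{K\}$. Finally $\int_x\{K_n\}=\int_x\{K_{n\kappa}\}=(\LL-1)\{U_\kappa\}$, since $\kappa$ is a norm from $K$.
\end{proof}

\begin{lemma}\label{reduced}
The class $\int_{\B G}\mathbf f$ is Artin.
\end{lemma}
\begin{proof}
By \eqref{XY}, the element $\mathbf f$ is a combination, with Artin coefficients, of $R_K[\mathcal F]$, $R_K[Y]$ and $\int_K[Y][\mathcal F]$. Geometrically these are products of two flag varieties, which have finitely many $E_6$-orbits. Up to unipotent groups, the stabilizers are Levi subgroups of type $D_4$, or with all factors of type $A$. Two orbits exchanged by the twisting involution contribute an element of $\Lambda\{K\}$, by Theorem \ref{spin}. This accounts for all of the third term. Consider now a stable orbit.

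For an orbit in $R_K\mathcal F$, the stabilizer in $E_6\rtimes\ZZ/2$ is generated, modulo its unipotent radical, by a split maximal torus and an element $n$. We can choose $n$ defined over $\ZZ$, so that $n^2$ is a point of the torus of order at most $2$. We get a gerbe under a torus split by $K$. Such a torus is a product of copies of $\gm$, $U_\kappa$ and $K^\times$.

The components of the gerbe under $\gm$ are $(\kappa,\pm1)=0$. The other components vanish because they vanish over $K$, and restriction to $K$ is injective on $H^2(F,U_\kappa)$ and $H^2(F,K^\times)$. So the gerbe is neutral, and its class is Artin.

Take an orbit in $R_KY$ whose Levi subgroup is not of type $D_4$. At all its points, the $P$-torsor over $K$ reduces to a special group and is trivial. Hence the class of its preimage in $R_K\mathcal F$ is its own class times $R_K(\{\mathcal F\}/\{Y\})$, an Artin unit. That preimage is a union of orbits already treated.

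For the remaining orbits, note that the normalizer of $M$ in $E_6\rtimes\ZZ/2$ is $M\rtimes(S_3\times\langle\sigma\rangle)$. The reductive part of the stabilizer is therefore conjugate to $M\rtimes\langle\sigma\rangle$ or to $M\rtimes\langle\pi\sigma\rangle$, with $\pi$ a transposition. The first case is Lemma \ref{levi}. In the second case, the twisted group is an extension of $K^\times$ by the quasi-split spin group of type ${}^2D_4$, and Theorem \ref{spin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{e67}]
The formula for $G$ follows from Lemmas \ref{division} and \ref{reduced} and Proposition \ref{count}.

Let $V$ be the $56$-dimensional representation of $E_7$. Then $V^{ss}$ is the complement of the invariant quartic. It is one orbit of $E_7\times\gm$, with stabilizer $E_6\rtimes\mu_4$, where a generator of $\mu_4$ acts by $\sigma$ \cite[\S3]{Ga}. The fibers of $\B(E_6\rtimes\mu_4)\to\B\mu_4$ are the stacks $\B G$, whose class is a fixed $\Lambda$-combination of $1$ and $\{K\}$. These two elements integrate to $\{\B\mu_4\}=1$ and $\{\B\mu_2\}=1$. Hence $\{[V^{ss}/E_7]\}\in\Lambda$.

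The proper Levi subgroups of $E_7$ have factors of type $A$, $D$ and $E_6$, so their classifying stacks have classes in $\Lambda$. By Lemma \ref{unstable} we get $(\LL^{56}-1)\{\B E_7\}\in\Lambda$, and Proposition \ref{count} concludes the proof.
\end{proof}

\section{On the failure of the formula}\label{failure}

\subsection{A numerical invariant}
Fix a prime $p$. For a smooth projective $F$-variety $X$, let $N_i(X)$ be the quotient of $\mathrm{CH}_i(X)/p$ by the kernel of the degree pairing with values in $\mathbb F_p$. It has finite dimension, being a subquotient of geometric \'etale cohomology. It satisfies the blow-up and projective bundle formulas. By Bittner's presentation \cite{Bit}, and because $\KK(F)$ is a localization of the Grothendieck ring of varieties \cite{E1}, the rule
$$
\textstyle\nu_p\{X\}=\sum_i\dim N_i(X)\,\LL^i
$$
extends to a $\Lambda$-linear map $\nu_p\colon\KK(F)\to\Lambda$. We have $\nu_p\{X\}=0$ if all closed points of $X$ have degree divisible by $p$.

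\begin{lemma}\label{rank}
Suppose that every finite extension of $F$ has degree a power of $p$. If $G$ is semisimple, the order of vanishing of $\nu_p\{G\}$ at $\LL=1$ is the $F$-rank of $G$.
\end{lemma}
\begin{proof}
Let $r$ be the rank and $P$ a minimal parabolic subgroup. Let $H$ be the quotient of a Levi subgroup of $P$ by its maximal split central torus. The map $G\to G/P$ is Zariski locally trivial, so
$$
\{G\}=\LL^m(\LL-1)^r\{G/P\times H\}
$$
for some $m$. Choose a smooth projective compactification $\overline H$ with simple normal crossings boundary. Since $H$ is anisotropic, Bruhat--Tits theory gives $H(F(\!(t)\!))=H(F[[t]])$. A rational point of the boundary would be the center of an arc contradicting this equality. So all closed points of the boundary have degree divisible by $p$.

Therefore $\nu_p\{G/P\times H\}=\nu_p\{G/P\times\overline H\}$. This is a non-zero polynomial with non-negative coefficients, and it does not vanish at $1$.
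\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of the Theorem in the introduction]
(1) The groups $\SL_n$ and $\mathrm{Sp}_{2n}$ are special, and $G_2$ is treated in \cite{PT}. The other types are covered by Propositions \ref{su} and \ref{f4} and Theorems \ref{spin}, \ref{triality} and \ref{e67}. For ${}^3D_4$, note that $\rho$ restricts to zero on $C_3$.

(2) The formula is Theorem \ref{triality}. The invariant $\nu_3$ vanishes on $\{E\}$ and $\{\widetilde E\}$, and it is $1$ on $\{D\}$. Hence $\nu_3(\rho)=1$, and the correction term is not zero.

(3) Since the Tits algebras are trivial, $G$ is the twist of a quasi-split group $G_0$ by a non-trivial $G_0$-torsor. In particular $\B G\cong\B G_0$. A torsor under a quasi-split simply connected group with no factor $E_8$ is trivial as soon as it has a zero-cycle of degree one \cite{Bl}. So for some prime $p$, our torsor stays non-trivial over the fixed field $F$ of a Sylow pro-$p$ subgroup of the absolute Galois group.

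The Borel subgroup of $G_0$ is special. Hence $G$ is not quasi-split over $F$, and its $F$-rank is smaller than that of $G_0$. Over $F$ the group $G_0$ cannot have type ${}^6D_4$, so $\{\B G\}=\{G_0\}^{-1}$ in $\KK(F)$ by (1). If the formula held for $G$, we would get $\{G\}=\{G_0\}$ in $\KK(F)$. This contradicts Lemma \ref{rank}.
\end{proof}

\end{document}
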